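\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cyc}{\chi_{\rm cyc}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Local epsilon factors of non-isolated singularities and
discriminants of Koszul complexes}
\author{Claude}
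\date{Autonomous unpublished manuscript}
\maketitle

\footnote[0]{\textit{Keywords}: Non-isolated singularity; Vanishing cycles;
Local epsilon factors; Arf invariant}
\footnote[0]{2020 \textit{Mathematics Subject Classification}.
Primary: 14B05, 14G17; Secondary: 11S40.}

\begin{abstract}
Let $f$ be a function on a smooth quasi-projective variety in characteristic
$p>0$ whose singular locus is proper, of any dimension. We determine the
local epsilon factor of the cohomology of its vanishing cycles, sign
included. For odd $p$, the sign is given by the discriminant of a symmetric
bilinear form on the cohomology of the complex $(\Omega^\bullet,df\wedge)$.

For $p=2$, it is given by an Arf invariant, which we construct without
assuming that the variety lifts. In even dimension, the Arf invariant is also
the signed discriminant of any lift modulo $8$. These results extend
Takeuchi's theorem on isolated singularities. We also treat lisse
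coefficients.
\end{abstract}

\section{Introduction}

Let $k$ be a perfect field of characteristic $p>0$ and let $X$ be a smooth
quasi-projective $k$-scheme purely of dimension $n$. Consider a function
$f\colon X\to\A^1_k=\Spec k[t]$ whose singular locus $Z=\{df=0\}$ is proper
over $k$ and lies over the origin. For a prime $\ell\neq p$, the cohomology
\[
V=R\Gamma(Z_{\bar k},R\Phi_f(\Ql))
\]
of the vanishing cycles is a complex of Galois representations of the local
field at the origin. Its total dimension and its local epsilon factor are the
contributions of $Z$ to the Euler characteristic and to the constant in the
functional equation of a zeta function.

When $Z$ is finite, both invariants are known. Deligne \cite[XVI]{SGA7}
proved that $(-1)^{n+1}\dimtot V$ is the Milnor number. Takeuchi
\cite[Theorem 5.4]{T1} refined this by computing the local epsilon factor
from the discriminant of the residue form on the Milnor algebra. Finiteness
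of $Z$ is a serious restriction. It fails for $n\geq2$ as soon as the fiber
has a multiple component, which is common for regular models. It also fails
for the zero function on a projective variety of positive dimension.

In this article, we remove this restriction in every dimension and every
positive characteristic. The Milnor algebra is replaced by the
finite-dimensional spaces
\[
H^j=H^j(X,(\Omega^\bullet_X,df\wedge)),\qquad h^j=\dim H^j.
\]
Coherent duality pairs $H^j$ with $H^{2n-j}$ and gives a non-degenerate
symmetric bilinear form $B_f$ on $H^n$. We put
\[
\mu=\sum_j(-1)^{n-j}h^j,\qquad
\disc(X,f)=(-1)^{\sum_{j>n}h^j}\det B_f\in k^\times/(k^\times)^2.
\]
For finite $Z$, these are the invariants used in \cite{T1}. In the
introduction we take $k$ to be finite with $q$ elements. Local epsilon
factors are formed with $\psi_k=\psi\circ\Tr_{k/\mathbb F_p}$, where $\psi$
is a fixed non-trivial character of $\mathbb F_p$.

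\begin{thm}[Theorem \ref{main}.1, $p$ odd]\label{A}
We have $\dimtot V=(-1)^{n+1}\mu$ and
\[
(-1)^{\dimtot V}\varepsilon_0(V,dt)=
\Bigl(\frac{(-2)^{n\mu}\disc(X,f)}{k}\Bigr)\,\tau^{(-1)^{n+1}n\mu},
\qquad \tau=-\sum_{x\in k}\psi_k(x^2).
\]
\end{thm}

Characteristic $2$ presents a new difficulty. In \cite{T1} the sign is read
off from a lift to the ring $W_3(k)$ of Witt vectors of length $3$. A
neighborhood of a point always lifts, but a neighborhood of $Z$ need not. We
therefore define an invariant $\Arf(X,f)\in k/\wp(k)$, where $\wp(x)=x^2-x$,
by a construction in characteristic $2$. For odd $n$ it is zero. For even
$n$, take a general pencil $(a,b)$ of quadrics and a small parameter $s$. Add
up the classical Arf invariants and Berlekamp discriminants of the singular
points of $f+sb/a$ near $Z$. Then repeat this on the base locus of the pencil
(Definition \ref{arf}).

\begin{thm}[Theorem \ref{main}.2--3, $p=2$]\label{B}
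The invariant $\Arf(X,f)$ does not depend on the pencils. We have
$\dimtot V=(-1)^{n+1}\mu$, the integer $n\mu$ is even, and
\[
(-1)^{\dimtot V}\varepsilon_0(V,dt)=
(-1)^{\Tr_{k/\mathbb F_2}\Arf(X,f)}\,q^{(-1)^{n+1}n\mu/2}.
\]
If $n$ is even and $(\tilde X,\tilde f)$ is any smooth lift of $(X,f)$ to
$W_3(k)$, then
\[
(-1)^{n\mu/2}\disc(\tilde X,\tilde f)=1+4[\Arf(X,f)]
\quad\text{in }W_3(k)^\times/(W_3(k)^\times)^2.
\]
\end{thm}

The dependence on lisse coefficients is governed by the localized top Chern
class $c(X,f)\in{\rm CH}_0(Z)$ of the section $df$ of $\Omega^1_X$.

\begin{thm}[Theorem \ref{main}.4, any $p$]\label{C}
Let $\F$ be a lisse $\Ql$-sheaf of rank $r$ on $X$, and write
$c(X,f)=\sum m_z[z]$. Then
\[
\varepsilon_0(R\Gamma(Z_{\bar k},R\Phi_f\F),dt)=\varepsilon_0(V,dt)^r
\prod_z\det({\rm Frob}_z,\F_{\bar z})^{(-1)^{n+1}m_z}.
\]
\end{thm}

Let us compare these statements with earlier work. For projective $f$, the
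formula for $\dimtot V$ is Bloch's conductor formula \cite{Bl}, proved in
equal characteristic by T.~Saito \cite{S2}. Yang--Zhao \cite{YZ} and
Bao--Xiong--Yang \cite{BXY} refine the total dimension for non-isolated
singularities to a class supported on $Z$; they do not consider epsilon
factors. For $f=0$ and odd $p$, Theorem \ref{A} is a form of Saito's theorem
on the determinant of cohomology \cite{S1}, and Theorem \ref{B} is a
counterpart of that theorem in characteristic $2$. For $f=0$, Theorem \ref{C}
is a case of the twist formula of \cite{UYZ}. The epsilon cycles of \cite{T3}
allow arbitrary sheaves, but work modulo roots of unity and so do not see the
signs studied here. The form $B_f$ is the coherent-duality description of a
quadratic Euler class \cite{LR,BW}.

Two questions are not settled here. We do not know how to dispense with
quasi-projectivity. Also, when $p=2$ and no lift exists, we do not express
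$\Arf(X,f)$ as the discriminant of a single form.

The proof is an induction on $\dim Z$. Perturbing $f$ to $f+sg$ is the idea
behind the L\^e--Iomdine formulas \cite{Ma}, and it is used for quasi-affine
$X$ in \cite{BXY}. In our situation $g$ must be allowed poles, since regular
functions do not separate the points of a proper $Z$. The family of functions
$f+sb/a$ then has a semistable limit with two components. One is $(X,f)$, and
the other has a smaller singular locus. We show that the discriminant and the
epsilon factor satisfy matching relations for such a limit, resembling the
double point relation of \cite{LP}. For epsilon factors we use Laumon's local
Fourier transform in a family, an idea taken from \cite{T2}. The continuity
theorem of \cite{T2} does not apply directly, because our singular loci are
not finite and our families are not smooth. The induction ends with isolated
singularities, where the epsilon factors are computed directly, so the main
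theorem of \cite{T1} is not used.

Section 2 contains linear algebra. Section 3 constructs the bilinear forms
and the deformations, and proves the relation for discriminants. Section 4
proves the relation for epsilon factors. Section 5 proves the main theorem
over any perfect field and applies it to root numbers of Jacobians.

We use the following notation.
\begin{enumerate}
\item $R\{s\}$ is the henselization of $R[s]$ at $(\mathfrak m_R,s)$, and
$\kappa$ is the perfection of the fraction field of $k\{s\}$. Characters of
the absolute Galois group $G_k$ are viewed as characters of $G_\kappa$
through the surjection $G_\kappa\to G_k$.
\item For $c\in k^\times$ ($p$ odd) or $c\in k$ ($p=2$), $\chi_c$ is the
quadratic Kummer or Artin--Schreier character. The character of $\Ql(1)$ is
$\cyc$. The Teichm\"uller lift of $a$ is $[a]$.
\item For $k'/k$ finite, $\delta_{k'/k}$ is the signature of the action of
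$G_k$ on the embeddings of $k'$, and ${\rm tr}$ is the transfer. If $p=2$, the
Berlekamp discriminant $b(k'/k)\in k/\wp(k)$ is the class corresponding to
$\delta_{k'/k}$.
\item Ranks and determinants of complexes are alternating sums and products.
\end{enumerate}

\tableofcontents

\section{On discriminants of perfect complexes}

\subsection{Pairings on perfect complexes}

Let $R$ be a local ring and $P$ a perfect complex. Let
$\beta\colon P\otimes^LP\to R$ be a perfect pairing in $D(R)$. A {\it model}
of $(P,\beta)$ is a bounded complex of finite free modules representing $P$,
together with a chain map representing $\beta$ whose components
$P^i\times P^{-i}\to R$ are all perfect. A minimal complex, that is, one with
zero differential modulo $\mathfrak m_R$, always gives a model. Indeed, a
quasi-isomorphism between minimal complexes is an isomorphism.

Given a model, choose bases. Let $r_i=\rk P^i$ and let $b_i$ be the
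determinant of the pairing $P^i\times P^{-i}\to R$. Put
\[
\disc(P,\beta)=(-1)^{r_2+r_4+r_6+\cdots}\prod_ib_i\ \in R^\times/(R^\times)^2.
\]
This does not depend on the bases. If the chain map is symmetric for the
Koszul sign rule, then $b_{-i}=(-1)^{ir_i}b_i$, so that
\begin{equation}\label{sym}
\disc(P,\beta)=(-1)^{r_1+r_2+r_3+\cdots}\,b_0.
\end{equation}

\begin{lm}\label{disc}
The class $\disc(P,\beta)$ is independent of the model. It commutes with
extension of scalars to any local ring and is multiplicative in orthogonal
sums. Moreover $\disc(P,-\beta)=(-1)^{\rk P}\disc(P,\beta)$.
\end{lm}
\begin{proof}
Only the independence needs proof. Two homotopic isomorphisms $P\to P^\vee$
differ by an automorphism $1+dh+hd=(1+hd)(1+dh)$. Since
$\det(1+hd|P^i)=\det(1+dh|P^{i+1})$, the product of its determinants on all
$P^i$ is a square. So we may change the chain map by a homotopy.

Write a model as $P_0\oplus C$ with $P_0$ minimal and $C$ contractible. The
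pairing is homotopic to the orthogonal sum of its restriction to $P_0$ and
any pairing on $C$. As $\rk C^i=\rk C^{-i}$, the complex $C$ is a sum of
complexes with bases $x,dx,y,dy$, where $\deg x=i\geq0$ and $\deg y=-i-1$. On
such a summand take the chain pairing whose non-zero values on the basis are
\[
\beta(x,dy)=\beta(dy,x)=1,\qquad \beta(dx,y)=(-1)^{i+1},\qquad
\beta(y,dx)=(-1)^i.
\]
For $i>0$, both $\prod b_j$ and the sign in the definition are $-1$. For
$i=0$, both are $1$. Thus $C$ contributes $1$, and we conclude by the
uniqueness of the minimal complex.
\end{proof}

\begin{lm}\label{lag}
Let $0\to N\to E\to Q\to0$ be an exact sequence of complexes of $R$-modules
with $N,Q$ perfect. Let $E\otimes E\to G$ be a chain map which kills
$N\otimes N$, and let $G\to R$ be a morphism in $D(R)$. Assume that the
induced pairings $N\otimes^LQ\to R$ and $Q\otimes^LN\to R$ are perfect and
correspond under the symmetry. Then the pairing on $E$ has discriminant
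$(-1)^{\rk N}$.
\end{lm}
\begin{proof}
We may replace $N,Q$ by minimal complexes and $E$ by a degreewise split
extension of them. The pairing factors through the bounded free complex
$(E\otimes E)/(N\otimes N)$, so it is represented by a chain map to $R$
killing $N\otimes N$. Its matrices are block anti-triangular with invertible
anti-diagonal blocks. Hence it has the same discriminant as the pairing on
$N\oplus Q$ given by these blocks alone. After a homotopy the latter pairing
is symmetric. Now (\ref{sym}) gives $(-1)^{\rk N}$.
\end{proof}

\subsection{Witt vectors of length three}

\begin{lm}\label{witt}
Let $p=2$.
\begin{enumerate}
\item Let $A\subset A'$ be perfect domains with $A$ integrally closed in
$A'$. A unit of $W_3(A)$ which is a square in $W_3(A')$ is a square in
$W_3(A)$.
\item For $k'/k$ finite, the trace form of $W_3(k')/W_3(k)$ has discriminant
$1+4[b(k'/k)]$. The norm of $1+4[a]$ is $1+4[\Tr_{k'/k}a]$.
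\item Let $\tilde Q$ be a non-degenerate quadratic form of even rank $n$ over
$W_3(k)$, with reduction $Q$. Its polar form has discriminant
$(-1)^{n/2}(1+4[\Arf Q])$.
\end{enumerate}
\end{lm}
\begin{proof}
1. The square of $[y_0](1+2[y_1]+4[y_2])$ is $[y_0^2](1+4[y_1+y_1^2])$. If it
lies in $W_3(A)$, then $y_0$ and $y_1$ are integral over $A$.

2. Over $W(k)[1/2]$, the square root of the discriminant defines the
unramified character $\delta_{k'/k}$. By \cite[Lemma 2.12.3]{T1}, a unit with
this property is $1+4[b(k'/k)]$ up to squares. The formula for the norm is
clear modulo $8$.

3. Write $\tilde Q$ as an orthogonal sum of forms $ax^2+xy+by^2$. Each has
determinant $-(1-4ab)$ and Arf invariant $ab$ modulo $2$ (cf.\ \cite{BM}).
\end{proof}

\section{Non-isolated singularities and symmetric bilinear forms}

\subsection{Bilinear forms of Koszul complexes}

Let $R$ be a noetherian local ring. Let $Y$ be a flat quasi-projective local
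complete intersection over $R$, purely of relative dimension $n$. Suppose
given a vector bundle $\E$ of rank $n$, an isomorphism
$\wedge^n\E\cong\omega_{Y/R}$, and a section $\sigma$ of $\E$ whose zero
scheme $Z$ is proper over $R$. Let $K$ be the complex with $\wedge^i\E$ in
degree $i-n$ and differential $\sigma\wedge$. It is acyclic outside $Z$. The
rule
\[
\alpha\otimes\alpha'\mapsto(-1)^{(n+1)i}\alpha\wedge\alpha'
\qquad(\alpha\in\wedge^i\E,\ \alpha'\in\wedge^{n-i}\E)
\]
defines a symmetric chain map $K\otimes K\to\omega_{Y/R}[n]$, which
identifies $K$ with $\mathcal Hom(K,\omega_{Y/R}[n])$.

Embed $Y$ in a projective space over $R$. The direct image of $K$ is a
perfect complex supported on $Z$. So $P=R\Gamma(Y,K)=R\Gamma_Z(Y,K)$ is
perfect. By coherent duality \cite{Co}, the trace
$R\Gamma_Z(Y,\omega_{Y/R}[n])\to R$ gives a perfect symmetric pairing on $P$,
compatible with base change. Conventions for the trace differ by a sign
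depending only on $n$. We fix it so that $dx_1\wedge\dots\wedge dx_n$ has
square $1$ for $(Y,\E,\sigma)=(\A^n,\Omega^1,\sum x_idx_i)$.

\begin{df}
For a function $f$ with proper singular locus on a smooth quasi-projective
$R$-scheme $X$, take $(\E,\sigma)=(\Omega^1_{X/R},df)$. We write $\mu(X,f)$
and $\disc(X,f)$ for the rank and the discriminant of $P$.
\end{df}

Over a field, (\ref{sym}) shows that these are the invariants of the
introduction. For finite $Z$ we recover the residue form of
\cite[Definition 3.12]{T1}; see \cite[Section 2]{BW}.

We need one computation. Call a singular point {\it non-degenerate} if the
Hessian determinant $h=\det(\partial_i\partial_jf)$ is invertible there. If
all singular points are non-degenerate, then $Z=\Spec R'$ is finite \'etale
over $R$, and the $\partial_if$ are \'etale coordinates along $Z$. By our
normalization, the form is then $(x,y)\mapsto\Tr_{R'/R}(xy/h)$ on $R'$. Hence
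\begin{equation}\label{morsedisc}
\mu(X,f)=\rk_RR',\qquad \disc(X,f)=\disc(R'/R)\,N_{R'/R}(h).
\end{equation}

\subsection{Semistable deformations}

Let $R_0$ be $k$, or $W_3(k)$ if $p=2$.

\begin{df}
A {\rm semistable deformation} over $R_0$ is a smooth quasi-projective
$R_0$-scheme $W$ of relative dimension $n+1$ with two functions $s,F$
satisfying the following conditions.
\begin{enumerate}
\item The divisor of $s$ is $X_1+X_2$, where $X_1,X_2$ are smooth over $R_0$
and meet transversally along $D$. The function $s$ is smooth outside $D$.
\item The union $Z_0$ of the singular loci of $F|_{X_1}$, $F|_{X_2}$ and
$F|_D$ is proper over $R_0$.
\end{enumerate}
\end{df}

Put $R=R_0\{s\}$ and $\E=\Omega^1_{W/R_0}(\log(X_1+X_2))/\langle
d\log s\rangle$. On $W\times_{\A^1}\Spec R$, the bundle $\E$ has the relative
dualizing sheaf as its determinant, and it agrees with the relative cotangent
bundle outside $D$. Near $D$, take coordinates $x,y,z_1,\dots,z_{n-1}$ with
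$s=xy$. Then the section $dF$ of $\E$ is
\[
(x\,\partial_xF-y\,\partial_yF)\,d\log x+\textstyle\sum_j\partial_{z_j}F\,dz_j.
\]
Thus its zero scheme has special fiber $Z_0$, as a set. Since $R$ is
henselian, this zero scheme is the disjoint union of a proper $R$-scheme $\Z$
and a scheme with empty special fiber. Remove the second part from
$W\times_{\A^1}\Spec R$ and call the result $\Y$. When $R_0=k$, we call
$(\Y_\kappa,F)$ the {\it generic fiber} of the deformation.

\begin{pr}\label{cohrel}
Let $\mu$ and $d\in R^\times/(R^\times)^2$ be the rank and the discriminant
attached to $(\Y,\E,dF)$. Then
\[
\mu=\mu(X_1,F)+\mu(X_2,F)+2\mu(D,F),
\]
and the image of $d$ under $R\to R_0$ is
$(-1)^{\mu(D,F)}\disc(X_1,F)\disc(X_2,F)$.
\end{pr}
\begin{proof}
Write $\mu_1,\mu_2,\mu_D$ for the three ranks. On $Y_0=X_1\cup X_2$, let $A$
be the Koszul complex of $(\E,dF)$. Let $C=K_{X_1}\oplus K_{X_2}$ be the sum
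of the Koszul complexes of the components. Let $N\subset C$ consist of the
pairs of forms with equal restrictions to $D$. Such pairs are exactly the
sections of $A$ with residue zero along $D$. Up to the signs of the
differentials, we get exact sequences
\[
0\to N\to C\to K_D[1]\to0,\qquad 0\to N\to A\to K_D\to0.
\]
They give $\rk R\Gamma(N)=\mu_1+\mu_2+\mu_D$ and the formula for $\mu$.

The trace maps embed $\omega_{X_1}\oplus\omega_{X_2}$ in $\omega_{Y_0}$.
Equip $E=A\oplus C$ with the pairing of $A$ minus that of $C$, valued in
$\omega_{Y_0}[n]$. Embed $N$ diagonally in $E$. The pairing vanishes on
$N\otimes N$, because it does so outside $D$. We claim that
\[
E/N\to R\mathcal Hom(N,\omega_{Y_0}[n])
\]
is an isomorphism term by term.

\'Etale locally, each sheaf involved is obtained from the corresponding
sheaves on the node $\{xy=0\}$ by tensoring with forms in the $z_j$. So it is
enough to treat the node. Let $\OO',\omega'$ be the structure sheaf and the
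dualizing sheaf of its normalization. The two terms of $A$, $C$, $N$ are
respectively
\[
(\OO,\omega),\qquad(\OO',\omega'),\qquad(\OO,\omega').
\]
Those of $E/N$ are therefore $(\OO',\omega)$. The claim is now duality for
the normalization, together with $R\mathcal Hom(\OO,\omega)=\omega$.

Apply $\Gamma_{Z_0}$ to the Godement resolutions of $N$, $E$, $E/N$ and
$\omega_{Y_0}[n]$. The cup product and the trace give the data of Lemma
\ref{lag}. Its hypotheses follow from the claim, coherent duality and the
commutativity of the cup product. Thus
\[
\disc R\Gamma(A)\cdot(-1)^{\mu_1+\mu_2}\disc(X_1,F)\disc(X_2,F)
=(-1)^{\mu_1+\mu_2+\mu_D}.
\]
Since $\disc R\Gamma(A)$ is the image of $d$, the assertion follows.
\end{proof}

\subsection{Deforming non-isolated singularities}\label{deform}

Assume that $k$ is infinite. Let $X\subset\PP^N_k$ be smooth and locally
closed, purely of dimension $n$. Let $f$ be a function on $X$ with proper
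singular locus $Z$.

\begin{lm}\label{bertini}
Choose a general quadratic form $a$, and then a general quadratic form $b$.
Put $H=X\cap\{a=0\}$ and $B=H\cap\{b=0\}$. After removing finitely many
closed points of $X\setminus Z$, the following hold.
\begin{enumerate}
\item $H$ and $B$ are smooth of codimension $1$ and $2$, or empty. As sets,
the singular loci of $f|_H$ and $f|_B$ are $Z\cap H$ and $Z\cap B$. If
$Z\neq\emptyset$, then $\dim(Z\cap H)<\dim Z$.
\item The function $f+sb/a$ on $(X\setminus H)_\kappa$ has finitely many
singular points. They are non-degenerate unless $p=2$ and $n$ is odd.
\end{enumerate}
\end{lm}
\begin{proof}
Quadratic forms generate the $2$-jets of $\OO(2)$ at every point of $X$.

1. Smoothness and the drop in dimension are Bertini's theorem. At a point
$x\notin Z$, the requirement that $a(x)=0$ and that $da(x)$ be a multiple of
$df(x)$ imposes $n$ independent linear conditions on $a$. So a general $a$
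satisfies it at only finitely many points, which we remove. Apply the same
argument to $(H,f|_H)$ and $b$.

2. The vanishing of $d(f+b/a)$ at a given point imposes $n$ independent
affine conditions on $b$. Unless $p=2$ and $n$ is odd, the vanishing of the
Hessian determinant imposes a further non-trivial condition. Hence $f+b/a$
has the required properties for all $b$ in a dense open subscheme of the
space of quadratic forms. If this open subscheme contains $b$, it contains
the generic point $sb$ of the line through $b$.
\end{proof}

From $(a,b)$ we construct two semistable deformations.

\smallskip
{\bf Deformation I.} Let $W$ be the total space of $\OO(-1)^{\otimes2}$ over
$X$, with tautological section $w$. Put
\[
s=aw,\qquad F=f+bw.
\]
Here $X_1=X$ is the zero section, $X_2=W|_H$ and $D=H$. A singular point of
$F|_{X_2}$ satisfies $b=0$ and $df|_H+w\,db|_H=0$. It therefore lies over
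$Z\cap B$, and then $w=0$. So the singular locus of $F|_{X_2}$ is $Z\cap B$,
and $Z_0=Z$. The generic fiber is an open subscheme of
$(X\setminus H)_\kappa$ with the function $f+sb/a$.

Suppose that $p=2$ and that $(\tilde X,\tilde f)$ is a smooth lift to
$W_3(k)$. The fourth power of any line bundle on $X$ lifts to $\tilde X$,
because $(x+2y)^4\equiv x^4\bmod8$. Hence $\tilde X$ is quasi-projective. If
we use the embedding of $X$ induced by one of $\tilde X$, then $a$ and $b$
lift. In this case Deformation I lifts to a semistable deformation over
$W_3(k)$ with first component $(\tilde X,\tilde f)$.

\smallskip
{\bf Deformation II.} Put
\[
W=\{(x,[y_0:y_1],s,v)\in X\times\PP^1\times\A^2\mid
y_0b=y_1a,\ y_0v=y_1s\},\qquad F=f+v.
\]
This is a line bundle over the blow-up $X'$ of $X$ along $B$. We have
$X_1=X'$, $X_2=H\times\A^1$ and $D=H$. The function $F|_{X_2}$ is smooth.
Since $f|_B$ is smooth outside $Z$, the set $Z_0$ is the inverse image of $Z$
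in $X'$.

For $s\neq0$ we have $F=f+sy_1/y_0$, which has no singular point on the
exceptional divisor. Say that a point of $(X\setminus H)_\kappa$ is {\it near
$Z$} if it specializes to a point of $Z$ and the value of $sb/a$ at it is
integral. As $W\to X\times\A^2$ is proper, the singular points of the generic
fiber are exactly the singular points of $f+sb/a$ near $Z$.

\section{Local Fourier transforms in semistable families}

In this section we argue with finite coefficient rings and then pass to the
$\ell$-adic limit. The cohomology groups concerned are finite, being direct
summands of those of constructible complexes on proper varieties. For a
function $h$, write $\LL(h)$ for the Artin--Schreier sheaf $\LL_\psi(-h/u)$,
where $u$ is a new variable. Let $K$ now denote the fraction field of
$k\{u\}$.

\subsection{Preliminaries on local epsilon factors}\label{prelim}

Let $U$ be the geometric generic fiber over $k\{u\}$ of the strict
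henselization of $\Spec k[t,u]$ at the origin. Let $V_0$ be a Galois
representation of the fraction field of $k\{t\}$, extended by zero over
$t=0$. Its local Fourier transform is the representation
\[
\mathfrak F(V_0)=H^1(U,V_0\otimes\LL(t))
\]
of $G_K$. We use the following results of Laumon \cite[1.3.1.2, 2.4.3]{La}.
\begin{itemize}
\item The extension by zero of $\LL(t)$ across $u=0$ is universally locally
acyclic over the $u$-line. In particular $R\Gamma(U,\LL(t))=0$.
\item $H^i(U,V_0\otimes\LL(t))=0$ for $i\neq1$. The representation
$\mathfrak F(V_0)$ has rank $\dimtot V_0$ and slopes $<1$. In particular its
determinant is tame.
\end{itemize}

Let $\theta$ be a character of $G_K$ of the form $\theta'\otimes\LL(\gamma)$
with $\theta'$ tame and $\gamma\in k$. This decomposition is unique. A
compatible system of roots $u^{1/m}$, $p\nmid m$, defines a section of the
map from the tame quotient of $G_K$ onto $G_k$. Let $\theta_1$ be the
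character of $G_k$ obtained by restricting $\theta'$ along this section. Put
\[
\varepsilon_{0,\bar k}(V_0,dt)=(\det\mathfrak F(V_0))_1.
\]
For finite $k$, Laumon's formula \cite[3.5.1.1]{La}, applied with the
uniformizer $-u$, says that
\begin{equation}\label{laumon}
\varepsilon_{0,\bar k}(V_0,dt)({\rm Frob}_k)=(-1)^{\dimtot V_0}\varepsilon_0(V_0,dt).
\end{equation}
For general $k$, this is the Fourier-transform description of the epsilon
character of Yasuda and Guignard used in \cite{T1} (see \cite{Gu,T2}). We
take it as the definition.

\subsection{Localization at the singular locus}

The next lemma lets us apply proper base change although $f$ is not proper.

\begin{lm}\label{excision}
Let $\bar Y$ be proper over a separably closed field, $Y\subset\bar Y$ open,
and $Z\subset Y$ closed and proper. If $P\in D^+(\bar Y)$ vanishes on
$Y\setminus Z$, then $R\Gamma(Z,P)$ is a direct summand of
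$R\Gamma(\bar Y,P)$. Consequently, if a morphism in $D^+(\bar Y)$ is an
isomorphism on $Y\setminus Z$ and on $R\Gamma(\bar Y,-)$, then it is an
isomorphism on $R\Gamma(Z,-)$.
\end{lm}
\begin{proof}
The complex $P$ is supported on the disjoint union of the closed subsets $Z$
and $\bar Y\setminus Y$. For the second assertion, take $P$ to be the cone.
\end{proof}

For schemes $Y$ and $T'$ over $T$, write $j_{T'}\colon Y\times_TT'\to Y$ for
the projection. We omit pullbacks from the notation.

\begin{lm}\label{vanish}
Let $T$ be a strictly henselian local $k[u]$-scheme with $u=0$ at the closed
point. Let $Y$ be of finite type over $T$, with a function $F$ and a lisse
sheaf $\F$. Let $y$ be a geometric point of the closed fiber. Suppose that,
near $y$, the function $F$ is the second component of an \'etale
$T$-morphism $Y\to Y'\times\A^1$. Then $Rj_{\tau*}(\F\otimes\LL(F))$ vanishes
at $y$ for every geometric point $\tau$ of $T[1/u]$.
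\end{lm}
\begin{proof}
By Laumon's theorem, the extension by zero of $\F\otimes\LL(F)$ is
universally locally acyclic over $Y'$ near $y$. Its stalk at $y$ is zero. So
its direct image under the map of strict localizations $Y_{(y)}\to Y'_{(y)}$
vanishes, and remains zero after any base change
\cite[Th.\ finitude, Appendice]{SGA45}. Make the base change to
$Y'_{(y)}\times_T\tau$ and take global sections.
\end{proof}

Let $X$ be smooth and quasi-projective over $k$, purely of dimension $n$. Let
$f$ be a function with proper singular locus $Z$, and $\F$ a lisse sheaf. The
nearby cycles of $\F\otimes\LL(f)$ on $X\times\Spec k\{u\}$ are supported on
$Z$, by Lemma \ref{vanish}. Put
\[
M(X,f,\F)=R\Gamma(Z_{\bar k},R\Psi(\F\otimes\LL(f))).
\]
This is a complex of representations of $G_K$. Its formation commutes with
extension of the perfect field $k$ \cite[Th.\ finitude, 3.7]{SGA45}. We omit
$\F$ when it is $\Ql$.

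\begin{pr}\label{fourier}
Suppose that $f(Z)\subset\{0\}$ and put $V=R\Gamma(Z_{\bar k},R\Phi_f\F)$.
Then $H^{i+1}(M(X,f,\F))\cong\mathfrak F(H^i(V))$.
\end{pr}
\begin{proof}
Let $S$ and $T$ be the strict henselizations of $\Spec k[t]$ and
$\Spec k[t,u]$ at the origin. Both $X\times_{\A^1}S$ and $X\times_{\A^1}T$
have closed fiber $f^{-1}(0)_{\bar k}$. On affine \'etale $T$-schemes $T'$,
the functor
\[
T'\mapsto R\Gamma(Z_{\bar k},Rj_{T'*}\F)
\]
satisfies descent, because restriction to $Z_{\bar k}$ is exact. It defines a
complex $A_T$ on $T$, whose sections over a pro-\'etale $T'$ are given by the
same formula. (It is a direct image of nearby cycles over a general base
\cite{Or}.) Define $A_S$ in the same way. Since $\LL(t)$ is locally constant
on $U$, we have
\[
M(X,f,\F)=R\Gamma(U,A_T\otimes\LL(t)).
\]

We claim that the natural map $A_S|_T\to A_T$ is an isomorphism. Compactify
$f$ and extend $\F$ by zero. Let $\tau$ be a geometric point of $T$. The map
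on stalks at $\tau$ is obtained by applying $R\Gamma(Z_{\bar k},-)$ to
\[
Rj_{S_{(\tau)}*}\F\to Rj_{T_{(\tau)}*}\F,
\]
restricted to the closed fiber. At points of $X\setminus Z$ both sides are
$\F$, since $f$ is smooth there. On the whole compactified closed fiber, both
have the cohomology of the fiber over $\tau$, by proper base change. Lemma
\ref{excision} proves the claim.

The cone of the map from the constant complex $R\Gamma(Z_{\bar k},\F)$ to
$A_S$ is the extension by zero of $V$. The constant complex contributes
nothing, as $R\Gamma(U,\LL(t))=0$. Hence
$M(X,f,\F)\cong R\Gamma(U,V\otimes\LL(t))$. All maps are Galois equivariant,
and the assertion follows.
\end{proof}

In general $f(Z)$ is finite. Over $\bar k$, the complex $M=M(X,f,\F)$ is a
sum of complexes $M_c$ indexed by the critical values $c$. Applying
Proposition \ref{fourier} to $f-c$, we see that $\det M$ is the product of a
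tame character and $\LL(\gamma)$, where
\begin{equation}\label{gamma}
\gamma=\sum_cc\cdot\rk M_c\in k.
\end{equation}
We can therefore define
\[
\varepsilon(X,f,\F)=(\det M(X,f,\F))_1^{-1}.
\]
If $f(Z)\subset\{0\}$, Proposition \ref{fourier} gives
\begin{equation}\label{ident}
\varepsilon(X,f,\F)=\varepsilon_{0,\bar k}(V,dt),\qquad\rk M(X,f,\F)=-\dimtot V.
\end{equation}

\subsection{Two direct computations}

For odd $p$, let $\rho_\psi$ be the character of
$H^1_c(\A^1_{\bar k},\LL_\psi(x^2))$. Its value at the Frobenius of a finite
field is $\tau$, and $\rho_\psi^2=\chi_{-1}\cyc^{-1}$. For $p=2$ and a
non-degenerate singular point $z$, let $Q_z$ be the quadratic part of $f$ at
$z$. We put
\[
\Arf_z(f)=\Tr_{k(z)/k}\Arf(Q_z)+b(k(z)/k)\in k/\wp(k).
\]

\begin{lm}\label{morse}
Suppose that all singular points of $f$ are non-degenerate. Put
$\mu=\mu(X,f)$.
\begin{enumerate}
\item If $p$ is odd, then
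$\varepsilon(X,f)=\chi_{(-2)^{n\mu}\disc(X,f)}\,\rho_\psi^{(-1)^{n+1}n\mu}$.
\item If $p=2$ and $n$ is even, then $\varepsilon(X,f)=\chi_\alpha\cyc^{n\mu/2}$
with $\alpha=\sum_z\Arf_z(f)$. For any smooth lift to $W_3(k)$, we have
$(-1)^{n\mu/2}\disc(\tilde X,\tilde f)=1+4[\alpha]$.
\end{enumerate}
\end{lm}
\begin{proof}
First let $Z$ be one rational point. In suitable \'etale coordinates, $f$ is
a constant plus its quadratic part $Q$, and the vanishing cycles have rank
one \cite[XV, 1.3.1, 2.2.5]{SGA7}. The constant only changes $\gamma$. By
Proposition \ref{fourier} and Lemma \ref{excision}, $M(\A^n,Q)$ is a non-zero
direct summand of $R\Gamma_c(\A^n_{\bar K},\LL(Q))$. The latter is
one-dimensional and lies in degree $n$, so the two coincide.

For odd $p$, diagonalizing $Q$ shows that its character is
$\chi_{(-2u)^nh}\rho_\psi^n$, where $h$ is the Hessian determinant. For
$p=2$, write $Q$ as a sum of forms $x^2+xy+cy^2$. Integrating first in $y$
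shows that each contributes $\chi_c\cyc^{-1}$. So the character is
$\chi_{\Arf Q}\cyc^{-n/2}$.

A general point $z$ contributes the representation induced from $k(z)$. The
determinant of the representation induced by a character $\theta$ is
$\delta_{k(z)/k}\cdot(\theta\circ{\rm tr})$. Transfer corresponds to the norm
for Kummer characters and to the trace for Artin--Schreier characters. For
odd $p$ we also have $\delta_{k(z)/k}=\chi_{\disc(k(z)/k)}$. Together with
(\ref{morsedisc}), this gives both formulas for $\varepsilon(X,f)$.

The singular locus of a lift is $\coprod_z\Spec W_3(k(z))$, and its Hessian
matrix at $z$ is the polar form of a lift of $Q_z$. The last assertion
follows from (\ref{morsedisc}) and Lemma \ref{witt}.2--3.
\end{proof}

\begin{lm}\label{odd}
If $p=2$ and $n$ is odd, then $m=\rk M(X,f)$ is even and
$\varepsilon(X,f)=\cyc^{nm/2}$.
\end{lm}
\begin{proof}
The sheaf $\LL(f)$ has a symmetric self-duality. Nearby cycles commute with
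Verdier duality \cite[4.2]{Il}, and $R\Psi\LL(f)$ has proper support. So the
cup product gives perfect pairings $H^i(M)\times H^{2n-i}(M)\to\Ql(-n)$. The
pairing on $H^n(M)$ is alternating because $n$ is odd. Hence $m$ is even and
$\det M=\cyc^{-nm/2}$.
\end{proof}

\subsection{Specialization}

\begin{pr}\label{etrel}
Let $(W,s,F)$ be a semistable deformation over $k$ and $\F$ a lisse sheaf on
$W$. For $Y=\Y_\kappa,X_1,X_2,D$, write $m(Y)=\rk M(Y,F,\F)$ and
$\varepsilon(Y)=\varepsilon(Y,F,\F)$. Then
\begin{align*}
m(\Y_\kappa)&=m(X_1)+m(X_2)-2m(D),\\
\varepsilon(\Y_\kappa)&=\varepsilon(X_1)\,\varepsilon(X_2)\,
\varepsilon(D)^{-2}\,\cyc^{-m(D)}.
\end{align*}
In particular, $\varepsilon(\Y_\kappa)$ comes from a character of $G_k$.
\end{pr}
\begin{proof}
Let $T_0$ be the henselization of $\Spec k[s,u]$ at the origin. Let $T$ be
its strict henselization and $\bar\eta$ a geometric generic point. Put
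$Y=\Y\times_{k\{s\}}T$ and $\mathcal G=\F\otimes\LL(F)$. Choose a
compactification $\bar Y$ defined over $T_0$, and extend $\mathcal G$ by
zero.

At a point of the closed fiber outside $Z_0$, the function $F$ is smooth on
$D$, or on the component $X_i$ if the point is not in $D$. So $F$ can be
taken as one of the coordinates $z_j$, or as a coordinate alongside $s$. Thus
Lemma \ref{vanish} applies at such points. By Lemma \ref{excision} and proper
base change,
\[
\mathcal M=R\Gamma(Z_{0,\bar k},Rj_{\bar\eta*}\mathcal G)
\]
is a direct summand of $R\Gamma_c(Y_{\bar\eta},\mathcal G)$. It is therefore
a complex of continuous finite-dimensional Galois representations of the
function field of $T_0$.

We determine $\mathcal M$ at each point $\xi$ of codimension one of $T$. Let
$\Psi_\xi$ be the nearby cycles of $\mathcal G$ on $\bar Y$ over the trait
$T_{(\bar\xi)}$. The natural map
$Rj_{\bar\eta*}\mathcal G\to Rj_{\bar\xi*}\Psi_\xi$ is an isomorphism on
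$R\Gamma(\bar Y,-)$, by proper base change over this trait. In each case
below, its target vanishes on the closed fiber of $Y$ outside $Z_0$. Lemma
\ref{excision} then gives an isomorphism
\begin{equation}\label{atxi}
\mathcal M\cong R\Gamma(Z_{0,\bar k},Rj_{\bar\xi*}\Psi_\xi),
\end{equation}
equivariant for the decomposition group.

\smallskip
{\it Case 1: $su\neq0$ at $\xi$.} Here $Y$ is smooth over the trait and
$\mathcal G$ is lisse. So $\Psi_\xi=\mathcal G$ on $Y_{\bar\xi}$, with
trivial action of inertia. The required vanishing is Lemma \ref{vanish}.
Hence $\mathcal M$ is unramified at $\xi$.

\smallskip
{\it Case 2: $\xi$ is the generic point of $\{u=0\}$.} Up to a purely
inseparable base change, $\Psi_\xi|_{Y_{\bar\xi}}$ is the complex defining
$M(\Y_\kappa,F,\F)$. It is supported on the geometric generic fiber of $\Z$.
So $Rj_{\bar\xi*}\Psi_\xi$ is supported on $\Z$ inside $Y$, which gives the
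vanishing. As $\Z$ is proper over $k\{s\}$, proper base change identifies the
right-hand side of (\ref{atxi}) with $M(\Y_\kappa,F,\F)$.

\smallskip
{\it Case 3: $\xi$ is the generic point of $\{s=0\}$.} Here $\mathcal G$ is
lisse and $Y$ is semistable over the trait. On $Y_{\bar\xi}$, the cohomology
sheaves of $\Psi_\xi$ are $\mathcal G$ in degree $0$ and $\mathcal G|_D(-1)$
in degree $1$. Inertia acts trivially on both \cite[XV]{SGA7}. We also have
the exact sequence
\[
0\to\mathcal G\to\mathcal G|_{X_1}\oplus\mathcal G|_{X_2}\to\mathcal G|_D\to0.
\]
Applying $Rj_{\bar\xi*}$ to the terms on $X_1,X_2,D$ gives the nearby cycles
that define their complexes $M$. These are supported on $Z_0$. Hence inertia
at $\xi$ acts unipotently on the cohomology of $\mathcal M$. With $F$ and
$\F$ understood, we get in the Grothendieck group
\begin{equation}\label{class}
[\mathcal M]=[M(X_1)]+[M(X_2)]-[M(D)]-[M(D)(-1)].
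\end{equation}

Cases 2 and 3 give the formula for the ranks. Let $\gamma\in\kappa$ be the
element (\ref{gamma}) for $\Y_\kappa$. The critical values are integral over
$k\{s\}$, because $\Z$ is proper. So $\gamma$ lies in the perfection of
$k\{s\}$, and $\LL(\gamma)$ is a lisse sheaf on $T_0[1/u]$. Consider the
character
\[
\theta=\det\mathcal M\otimes\LL(\gamma)^{-1}.
\]
By Cases 1 and 3 and purity, $\theta$ is unramified on $T_0[1/u]$. By Case 2,
it is tame along $u=0$. By Abhyankar's lemma, it extends over the scheme
obtained from $T_0$ by adjoining all $u^{1/m}$ with $p\nmid m$. This scheme
is henselian local with residue field $k$, so there $\theta$ is a character
$\theta_0$ of $G_k$.

Restricting to $\{u=0\}$, we find $\varepsilon(\Y_\kappa)^{-1}=\theta_0$ on
$G_\kappa$. Restricting to $\{s=0\}$, we find that the determinant of
(\ref{class}) is $\LL(\gamma(0))$ times a tame character $\theta'$ with
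$\theta'_1=\theta_0$. Comparing the two descriptions of $\theta_0$ gives the
second formula.
\end{proof}

\section{Milnor formula for local epsilon factors}

Throughout this section $k$ is perfect, $X$ is smooth and quasi-projective
purely of dimension $n$, and $f$ has proper singular locus $Z$. We do not
assume that $f(Z)\subset\{0\}$. A proper union of connected components of a
larger singular locus can be treated by shrinking $X$.

\subsection{Arf invariants and zero-cycles}

\begin{df}\label{arf}
Let $p=2$. If $n$ is odd or $X$ is empty, put $\Arf(X,f)=0$. If $n$ is even
and $k$ is infinite, choose $(a,b)$ as in Lemma \ref{bertini} and define
recursively
\[
\Arf(X,f)=\Arf(B,f|_B)+\sum_z\Arf_z(f+sb/a)\ \in\kappa/\wp(\kappa),
\]
where $z$ runs through the singular points of $f+sb/a$ near $Z$. If $k$ is
finite, first extend scalars to the perfection of a rational function field
over $k$.
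\end{df}

Part of the main theorem is that this class lies in the subgroup $k/\wp(k)$
and is independent of all choices.

For a lisse sheaf $L$ of rank one on $Z$ and a zero-cycle $c=\sum m_z[z]$,
put
\[
\langle L,c\rangle=\prod_z(L_z\circ{\rm tr}_{k(z)/k})^{m_z}.
\]
This character of $G_k$ is the norm of $L$ along $c$
\cite[XVII, 6.3]{SGA4}. Norms along finite flat morphisms commute with base
change, and the fundamental groups of $\PP^1_k$ and of $k\{s\}$ are both
$G_k$. So the pairing factors through ${\rm CH}_0(Z)$, and it is compatible
with specialization in a proper $k\{s\}$-scheme. Let
$c(X,f)\in{\rm CH}_0(Z)$ be the localized top Chern class of
$(\Omega^1_X,df)$ \cite[14.1]{Fu}.

\begin{lm}\label{chern}
In a semistable deformation over $k$, the class $c(\Y_\kappa,F)$ specializes
to $c(X_1,F)+c(X_2,F)+2c(D,F)$ in ${\rm CH}_0(Z_0)$.
\end{lm}
\begin{proof}
For a smooth subscheme $Y\subset W$, the class $c(Y,F)$ is the refined
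pullback of the conormal bundle $T^*_YW$ by the section $dF$ of $T^*W$. Write
covectors near $D$ as $\xi\,dx+\eta\,dy+\sum\zeta_jdz_j$. The closure of the
conormal bundle of the generic fiber is the flat complete intersection
\[
xy=s,\qquad x\xi=y\eta,\qquad\zeta_1=\dots=\zeta_{n-1}=0.
\]
Its inverse image under $dF$ is $\Z$. Its special fiber has cycle
$[T^*_{X_1}W]+[T^*_{X_2}W]+2[T^*_DW]$. Since refined pullback commutes with
specialization \cite[20.3]{Fu}, the lemma follows.
\end{proof}

\subsection{Main result}

\begin{thm}\label{main}
Put $\mu=\mu(X,f)$. Then $\rk M(X,f)=(-1)^n\mu$, and the following hold.
\begin{enumerate}
\item If $p$ is odd, then
\[
\varepsilon(X,f)=\chi_{(-2)^{n\mu}\disc(X,f)}\cdot\rho_\psi^{(-1)^{n+1}n\mu}.
\]
\item If $p=2$, then $n\mu$ is even, $\Arf(X,f)$ is a well-defined element of
$k/\wp(k)$, and
\[
\varepsilon(X,f)=\chi_{\Arf(X,f)}\cdot\cyc^{(-1)^nn\mu/2}.
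\]
\item If $p=2$, $n$ is even and $(\tilde X,\tilde f)$ is a smooth lift to
$W_3(k)$, then
\[
(-1)^{n\mu/2}\disc(\tilde X,\tilde f)=1+4[\Arf(X,f)]
\]
modulo squares.
\item For any $p$ and any lisse sheaf $\F$ of rank $r$, we have
$\rk M(X,f,\F)=(-1)^nr\mu$ and
\[
\varepsilon(X,f,\F)=\varepsilon(X,f)^r\cdot
\langle\det\F,c(X,f)\rangle^{(-1)^{n+1}}.
\]
\end{enumerate}
\end{thm}

Theorems \ref{A}--\ref{C} follow by (\ref{ident}) and (\ref{laumon}). If $Z$
is finite, we may take $X$ affine, and then a lift exists. Parts 1--3 recover
the formulas of \cite{T1} in this case; the Arf invariant defined there also
vanishes for odd $n$ \cite[Proposition 4.14]{T1}.

\begin{proof}
Let $k'$ be the perfection of a rational function field over $k$. The map
$G_{k'}\to G_k$ is surjective, and Lemma \ref{witt}.1 applies to $k\subset
k'$. So we may assume that $k$ is infinite.

Except in part 2, we use Deformation I and induction on $\dim Z$, for all $n$
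at once. The case $Z=\emptyset$ is trivial. If $Z\neq\emptyset$, the
induction hypothesis applies to $(X_2,F)$ and $(D,F)$, while
$(X_1,F)=(X,f)$. We use the subscripts $\kappa,1,2,D$ for invariants of
$\Y_\kappa,X_1,X_2,D$, and write $m$ for the rank of $M$.

\smallskip
{\it Ranks.} The generic fiber has isolated singularities. Deligne's Milnor
formula \cite[XVI, 2.4]{SGA7} and (\ref{ident}) give
$m_\kappa=(-1)^n\mu_\kappa$. By Propositions \ref{cohrel} and \ref{etrel},
\[
\mu_\kappa=\mu_1+\mu_2+2\mu_D,\qquad m_\kappa=m_1+m_2-2m_D.
\]
By induction $m_2=(-1)^n\mu_2$ and $m_D=(-1)^{n-1}\mu_D$. Hence
$m_1=(-1)^n\mu_1$.

\smallskip
{\it Part 1.} In dimension $n$, put $e=\varepsilon\cdot\rho_\psi^{nm}$. We
must show that $e=\chi_{(-2)^{n\mu}\disc}$. By induction
$\varepsilon_D^{-2}=\rho_\psi^{2(n-1)m_D}$. Since
$\cyc^{-1}=\chi_{-1}\rho_\psi^2$, Proposition \ref{etrel} becomes
\[
e_\kappa=e_1e_2\,\chi_{-1}^{\mu_D}.
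\]
Reduction identifies the square classes of $k\{s\}^\times$ with those of
$k^\times$. So Proposition \ref{cohrel} gives, modulo squares in $\kappa$,
\[
(-2)^{n\mu_\kappa}\disc_\kappa=
(-2)^{n\mu_1}\disc_1\cdot(-2)^{n\mu_2}\disc_2\cdot(-1)^{\mu_D}.
\]
The required equality holds for $\Y_\kappa$ by Lemma \ref{morse}.1 and for
$X_2$ by induction. Hence it holds for $X_1$.

\smallskip
{\it Part 2.} For odd $n$, this is Lemma \ref{odd}. For even $n$, put
$e=\varepsilon\cdot\cyc^{-nm/2}$. In any semistable deformation of even
relative dimension, $D$ has odd dimension. So Lemma \ref{odd} turns
Proposition \ref{etrel} into
\begin{equation}\label{two}
e_\kappa=e_1e_2.
\end{equation}
Apply this to Deformation II. There $e_2=1$, since $F|_{X_2}$ is smooth.
Nearby cycles commute with direct image by the blow-up $X'\to X$, so
\[
[M(X',f)]=[M(X,f)]+[M(B,f)(-1)].
\]
This gives $e_1=e(X,f)\,e(B,f)$. By Lemma \ref{morse}.2, we obtain
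\[
e(X,f)\,e(B,f)=\chi_\alpha,\qquad\alpha=\sum_z\Arf_z(f+sb/a),
\]
where $z$ runs through the singular points near $Z$. By induction on $n$, it
follows that $e(X,f)$ is the character attached to the class in Definition
\ref{arf}. But $e(X,f)$ is a character of $G_k$ defined without any choice.
So this class lies in $k/\wp(k)$ and is independent of the choices.

\smallskip
{\it Part 3.} Use the lift of Deformation I over $W_3(k)$ constructed in
\S\ref{deform}. Let $d$ be its discriminant, a square class of units of
$R=W_3(k)\{s\}$. Let $\OO'$ be the perfection of $k\{s\}$. Consider the maps
\[
R\xrightarrow{\,s\mapsto[s]\,}W_3(\OO'),\qquad
W_3(\OO')\to W_3(\kappa),\qquad W_3(\OO')\to W_3(k).
\]
Put $\alpha=\Arf(X_1,F)+\Arf(X_2,F)\in k/\wp(k)$. By (\ref{two}) and part 2,
we have $e_\kappa=\chi_\alpha$.

The base change of the deformation to $W_3(\kappa)$ is a smooth lift of the
generic fiber. By Lemma \ref{morse}.2, the equality
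\[
(-1)^{n\mu_\kappa/2}d=1+4[\alpha]
\]
holds modulo squares in $W_3(\kappa)$. By Lemma \ref{witt}.1 it holds in
$W_3(\OO')$, and hence in $W_3(k)$. Now $\mu_D$ is even by Lemma \ref{odd}.
So Proposition \ref{cohrel} rewrites this equality as
\[
(-1)^{n\mu_1/2}\disc(\tilde X_1,\tilde F)\cdot
(-1)^{n\mu_2/2}\disc(\tilde X_2,\tilde F)=1+4[\alpha].
\]
By induction, the factor belonging to $\tilde X_2$ is $1+4[\Arf(X_2,F)]$.
Dividing by it proves the assertion.

\smallskip
{\it Part 4.} Suppose first that $Z$ is finite. Over $k(z)$, the contribution
of a point $z$ to $M(X,f,\F)$ is $M_z\otimes\F_z$, where $M_z$ is its
contribution for the constant sheaf. The rank of $M_z$ is $(-1)^n$ times the
multiplicity of $z$ in $c(X,f)$. The formula for the determinant of an
induced representation gives the assertion.

In general, pull $\F$ back to Deformation I. The assertion on ranks follows
as before. Let $g=\varepsilon(-,F,\F)/\varepsilon(-,F)^r$. The cyclotomic
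factors in Proposition \ref{etrel} cancel, and we get
$g_\kappa=g_1g_2g_D^{-2}$. By Lemma \ref{chern}, the characters
$\langle\det\F,c(Y,F)\rangle^{(-1)^{\dim Y+1}}$ satisfy the same relation.
The two agree for $\Y_\kappa$ by the finite case, and for $X_2$ and $D$ by
induction. Hence they agree for $X_1$.
\end{proof}

\subsection{Examples: functional equations and root numbers}

If $X$ is projective and $f=0$, then $M(X,0)=R\Gamma(X_{\bar k},\Ql)$.
Poincar\'e duality and Theorem \ref{main} give the following.

\begin{cor}
Let $X$ be smooth and projective of even dimension $n$ over a perfect field
of characteristic $2$. Then $\det H^n(X_{\bar k},\Ql(n/2))$ is the
Artin--Schreier character of $\Arf(X,0)$. If $X$ lifts to $W_3(k)$, this
class is determined, through Theorem \ref{main}.3, by the discriminant of the
Hodge cohomology of the lift.
\end{cor}

Next, let $k$ be finite and let $C$ be a smooth curve with a rational point
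$c$ and a local parameter $t$ at $c$. Let $\pi\colon X\to C$ be a flat
projective morphism from a smooth surface, with smooth and geometrically
connected generic fiber. Shrink $C$ so that $t$ is \'etale and $\pi$ is
smooth outside $c$, and put $f=t\circ\pi$. We make no assumption on the
multiplicities or the singularities of the fiber $X_c$.

\begin{cor}
Let $\nu$ be the number of irreducible components of the $k$-scheme $X_c$,
and put $\mu=\mu(X,f)$. The local root number at $c$ of the Jacobian of the
generic fiber is
\[
w=(-1)^{\mu+\nu-1}\times
\begin{cases}
\Bigl(\dfrac{(-1)^\mu\disc(X,f)}{k}\Bigr)&\text{if $p$ is odd},\\[3mm]
(-1)^{\Tr_{k/\mathbb F_2}\Arf(X,f)}&\text{if }p=2.
\end{cases}
\]
\end{cor}
\begin{proof}
We have $[V]=[R\Gamma(X_{\bar\eta},\Ql)]-[R\Gamma(X_{\bar c},\Ql)]$. The
terms in degree $0$ cancel. The group $H^1(X_{\bar c})$ is the space of
inertia invariants of $H^1(X_{\bar\eta})$ \cite[Section 1]{Bl}. So degree $1$
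contributes $w^{-1}$ to $\varepsilon_0(V,dt)$, up to a power of $q$.

For an unramified representation, $\varepsilon_0(-,dt)$ is the determinant of
$-{\rm Frob}_k$. The group $H^2(X_{\bar c})(1)$ is a permutation
representation with $\nu$ orbits, and $H^2(X_{\bar\eta})(1)$ is trivial of
rank one. So degree $2$ contributes $(-1)^{\nu-1}$, up to a power of $q$. Now
apply Theorems \ref{A} and \ref{B} with $n=2$, using
$\tau^2=(\frac{-1}{k})q$.
\end{proof}

For instance, an irreducible fiber whose only singularity is a split node has
$\mu=\nu=1$, with $\disc(X,f)=-1$ for odd $p$ and $\Arf(X,f)=0$ for $p=2$.
The corollary returns the familiar value $w=-1$.

\end{document}
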